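\documentclass[english]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}\newcommand{\Lc}{\mathcal L}
\newcommand{\Xc}{\mathcal X}\newcommand{\Cc}{\mathcal C}
\newcommand{\Ac}{\mathcal A}\newcommand{\Nc}{\mathcal N}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\artanh}{artanh}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}
\begin{center}
{\Large Convergence of the Nonlocal Allen-Cahn Equation to Brakke Flow}
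\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent\textbf{Abstract.}
We show that the sharp interface limit of the nonlocal Allen-Cahn equation with a radial $W^{1,1}$-kernel is an integral Brakke flow, for all times and all initial data of bounded energy. This holds in every dimension, with an additional monotonicity condition on the kernel in dimension two. The range of the kernel may be comparable to the interface thickness, as long as the ratio stays below the threshold for discontinuous profiles. In place of a monotonicity formula, the proof combines a rank property of a nonlocal stress tensor, an entropy inequality and a sliding argument. We also prove the lower bound for the sharp interface limit of the Ising-Kac action functional, which was left open by Bertini, Butt\`a and Pisante.
\end{abstract}

\section{Introduction}
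Let $n\ge2$ and $\T^n=\R^n/(2\pi\Z)^n$. The subject of this paper is the nonlocal Allen-Cahn equation
\begin{alignat}{2}
\partial_tc_\eps+\Lc_\eta c_\eps+\frac1{\eps^2}f'(c_\eps)&=0&\quad&\text{in }\T^n\times(0,\infty),\label{AC1}\\
c_\eps|_{t=0}&=c_{0,\eps}&&\text{in }\T^n.\label{AC2}
\end{alignat}
The wells $\pm1$ of the potential $f$ correspond to two phases, and $\eps$ is the width of the layer between them. Diffusion is modelled by
\[
\Lc_\eta c(x):=\int_{\R^n}J_\eta(z)\big(c(x)-c(x+z)\big)\,dz,\qquad J_\eta:=\eta^{-n-2}J(\cdot/\eta),
\]
where $J$ is a radial integrable kernel. With the energy measure
\[
\mu_\eps(c):=\Big(\frac\eps4\int_{\R^n}J_\eta(z)|c(x+z)-c(x)|^2\,dz+\frac1\eps f(c(x))\Big)dx
\]
we define the energy and its dissipation,
\[
E_\eps(c):=\mu_\eps(c)(\T^n),\qquad D_\eps(c):=\eps\int_{\T^n}\Big|\Lc_\eta c+\frac1{\eps^2}f'(c)\Big|^2dx .
\]
Solutions satisfy $\frac d{dt}E_\eps(c_\eps)=-D_\eps(c_\eps)$.

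For the local equation, with $-\Delta$ in place of $\Lc_\eta$, convergence to a smooth mean curvature flow is due to de Mottoni, Schatzman \cite{dMS} and Chen \cite{Chen}. Ilmanen \cite{Ilm93} proved that the energy measures converge to a Brakke flow, through all singularities. Soner \cite{Soner} admitted general initial data, and Tonegawa \cite{Ton} showed that the multiplicity is an integer. The static counterparts are the theorems of Hutchinson, Tonegawa \cite{HT} and, for $n\le3$, of R\"oger, Sch\"atzle \cite{RS}.

For \eqref{AC1}, Abels, Hurm, Moser \cite{AHM} obtained convergence with rates for $n\le3$. They need a smooth limit flow, well-prepared data and $\eta\le c\eps^{16+M+1/2}$ with $M\ge2$. For $\eta$ proportional to $\eps$, nonlocal equations of this type were treated with the comparison principle by De Masi, Orlandi, Presutti, Triolo \cite{DOPT}, Katsoulakis, Souganidis \cite{KS} and Barles, Souganidis \cite{BS}. That method identifies the phases outside the level set flow. It does not describe the limit of the energy, nor the interface once the level set flow fattens.

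Our aim is the nonlocal version of the theorems of Ilmanen, Soner and Tonegawa. Their proofs rest on a monotonicity formula, which in turn requires an upper bound for the discrepancy $\frac\eps2|\nabla c|^2-\frac1\eps f(c)$. No such bound is known for $\Lc_\eta$ when $\eta$ is comparable to $\eps$. Bertini, Butt\`a, Pisante \cite{BBP} single out this obstacle in their study of the Ising-Kac model. They leave open whether general configurations are asymptotically one-dimensional, and how to associate varifolds with curvature bounds to them.

We proceed as follows. First, we construct a stress tensor whose local averages have positive trace on every two-dimensional plane. Second, we deduce from this an entropy inequality along the heat flow, which bounds the $(n-1)$-dimensional density ratios on average. This step is in the spirit of the heat flow methods for PDE-constrained measures of Gennaioli, Rindler \cite{GR} and De Philippis, Gennaioli, Pigati, Rindler \cite{DGPR}; the latter also work with the entropy. Third, we slide radial barriers as in Savin \cite{Savin}, and show that the density bound would fail if a positive fraction of the energy were not one-dimensional at scale $\eps$.

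Let $\theta$ be the optimal profile for the limit ratio $\lambda=\lim\eta/\eps$ and let $\sigma$ be its energy, cf.~Lemma \ref{profile}. Set $\kappa:=\sigma/\|\theta'\|_{L^2(\R)}^2$. The assumptions and the interval $I\supseteq[-1,1]$ are specified in Section \ref{assumptions}. Our main theorem reads:

\begin{Theorem}[\textbf{Convergence}]\label{main}
Let \ref{A1}-\ref{A3} hold and let $c_\eps$ solve \eqref{AC1}-\eqref{AC2} for measurable $c_{0,\eps}:\T^n\to I$ with $\sup_\eps E_\eps(c_{0,\eps})<\infty$. Then along a subsequence:
\begin{enumerate}
\item $c_\eps\to c$ in $L^1(\T^n)$, locally uniformly in time, with $|c|=1$ a.e. Moreover, $\mu_\eps(c_\eps(t))\overset*\rightharpoonup\mu_t$ for every $t\ge0$.
\item For a.e.~$t$ we have $\mu_t=\sigma\|V_t\|$ and $|\nabla c(t)|\le2\|V_t\|$, where $V_t$ is an integral $(n-1)$-varifold with mean curvature vector $H\in L^2(d\mu_t\,dt)$.
\item For all $0\le t_1<t_2$ and all non-negative $\phi\in C^2(\T^n\times[0,\infty))$,
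\[
\int\phi(\cdot,t)\,d\mu_t\Big|_{t=t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi+\kappa\,\nabla\phi\cdot H-\kappa\,\phi|H|^2\big)\,d\mu_t\,dt .
\]
\end{enumerate}
\end{Theorem}

As Sato \cite{Sato} and Mugnai, R\"oger \cite{MR} did in the local case, we derive this from a statement at fixed time. It is the nonlocal counterpart of \cite{RS}.

\begin{Theorem}[\textbf{Compactness}]\label{static}
Let \ref{A1}-\ref{A3} hold and let $c_\eps:\T^n\to I$ be measurable with $\sup_\eps(E_\eps(c_\eps)+D_\eps(c_\eps))<\infty$. Then along a subsequence $c_\eps\to c\in BV(\T^n;\{\pm1\})$ in $L^1$ and $\mu_\eps(c_\eps)\overset*\rightharpoonup\sigma\|V\|$, where $V$ is an integral $(n-1)$-varifold with $|\nabla c|\le2\|V\|$ and
\[
\sigma\kappa\int|H|^2\,d\|V\|\le\liminf_{\eps\to0}D_\eps(c_\eps).
\]
\end{Theorem}

\begin{Remark}\upshape
If $\eta=o(\eps)$, which includes the regime of \cite{AHM}, then $\kappa=1$. If $\mu_0$ is carried by a smooth closed hypersurface, the inclusion principle for Brakke flows \cite{Ilm94} confines $\mu_t$ to its classical evolution with velocity $\kappa H$, as long as the latter exists. Unlike \cite{AHM}, we obtain no rates. As in the local theory, higher multiplicity is not excluded.
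\end{Remark}

Section \ref{prelim} collects the assumptions, the main inequalities and the facts on stationary solutions. Theorem \ref{static} is proved in Section \ref{secstatic} and Theorem \ref{main} in Section \ref{secmain}. In Section \ref{secKac} we apply the results to the problem of \cite{BBP} and prove the lower bound for the Ising-Kac action, including the cost of nucleation.

\section{Preliminaries}\label{prelim}
\subsection{Notation}
We mostly use the stretched variable $y=x/\eps$. For $c:\T^n\to I$ let $u(y):=c(\eps y)$, a periodic function on $\R^n$. With $\lambda_\eps:=\eta/\eps$ we set
\[
\Lc:=\Lc_{\lambda_\eps},\qquad w:=\Lc u+f'(u),\qquad e(u):=\frac14\int J_{\lambda_\eps}(z)|u(\cdot+z)-u|^2\,dz+f(u).
\]
We write $\av q:=\eps^{n-1}\int_{\eps^{-1}\T^n}q\,dy$, so that $E_\eps(c)=\av{e(u)}$ and $D_\eps(c)=\eps^{-2}\av{w^2}$. Inside $\av\cdot$, test functions on $\T^n$ and their $x$-derivatives are evaluated at $x=\eps y$.

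For $R\ge1$ let $\omega(y):=c_nR^{-n}(1+|y|^2/R^2)^{-(n+1)/2}$ be the Poisson kernel. It satisfies $\int\omega=1$, $|\nabla\omega|\le C\omega/R$ and $\omega*\omega\le2\omega$. We define
\[
\ol q:=\omega*q,\qquad[q]:=\big(\ol{|q|^2}\big)^{1/2},\qquad m:=\ol{f(u)+w^2}.
\]
At each point, $[\,\cdot\,]$ is a weighted $L^2$-norm. For kernels $\varrho$ supported in a fixed ball we have $[\varrho*q]\le C\|\varrho\|_{L^1}[q]$. A hat denotes the Fourier transform, and the divergence of a matrix field is taken row by row.

A finite measure $V$ on $\T^n\times\mathbb S^{n-1}$ is regarded as a varifold by forgetting the sign of the normal $\nu$. Its weight is $\|V\|$ and its first variation is $\delta V(X)=\int(\Id-\nu\otimes\nu):\nabla X\,dV$. It has mean curvature vector $H$ if $\delta V(X)=-\int H\cdot X\,d\|V\|$. Constants $c,C>0$ do not depend on $\eps$.

\subsection{Assumptions}\label{assumptions}
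\begin{enumerate}[label=\textnormal{(A.\arabic*)}]
\item\label{A1} $J\in W^{1,1}(\R^n)$ is non-negative, radial and compactly supported, with $\int Jz_1^2\,dz=2$. If $n=2$, we also require that
\begin{equation}\label{mono}
\xi\mapsto\big(\hat J(0)-\hat J(\xi)\big)/|\xi|^2\quad\text{is radially non-increasing.}
\end{equation}
\item\label{A2} $I=[-R_0,R_0]$ with $R_0\ge1$. The potential $f\in C^\infty(\R)$ satisfies $f(\pm1)=f'(\pm1)=0$, $f''(\pm1)>0$, $f>0$ in $(-1,1)$, and $sf'(s)>0$ for $1<|s|\le R_0$.
\item\label{A3} $\eps\to0$ along a sequence and $\lambda_\eps\to\lambda\in[0,\lambda_*)$, where $\lambda_*^2:=\|J\|_{L^1}/\max_I(-f'')$.
\end{enumerate}
We fix $\delta,\gamma>0$ such that $f''(s)\ge\gamma$ for $1-2\delta\le|s|\le1$.

\begin{Remark}\upshape
Property \eqref{mono} always holds for $n\ge3$, so all kernels of \cite{AHM} are admissible for $n=3$. For $n=2$ it holds if $J$ is radially non-increasing. Indeed, in both cases the marginal
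\[
\int_{\R^{n-1}}J(s,z')\,dz'=C\int_{|s|}^\infty J(r)\,r\,(r^2-s^2)^{\frac{n-3}2}dr
\]
is non-increasing in $|s|$. It is therefore a superposition of indicators of symmetric intervals, and the quotient in \eqref{mono} is a superposition of dilates of $(t-\sin t)/t^3$. The derivative of this function has the sign of $3\sin t/(2+\cos t)-t$, which vanishes at $0$ and has derivative $-(1-\cos t)^2/(2+\cos t)^2$.

If $R_0=1$ and $\lambda>\lambda_*$, the function $g$ in \eqref{reg} below is not monotone on $[-1,1]$, and then no continuous increasing profile exists, cf.~\cite{BFRW}.
\end{Remark}

\subsection{Inequalities}
For a function $q$ on $\T^n$ we write $q_s:=e^{s\Delta}q$. The use of the quotient $S_s/\varrho_s$ in the next proof is related to \cite{GR,DGPR}.

\begin{Theorem}[\textbf{Entropy Inequality}]\label{entropy}
Let $\varrho,h\ge0$ and $S:\T^n\to\R^{n\times n}$ be smooth, and suppose that
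\[
|S|\le C_0\varrho,\qquad\tr(PS)\ge c_0\varrho,\qquad|\dv S|^2\le\varrho h
\]
for all orthogonal projections $P$ of rank two, where $c_0>0$. For $b>0$ let $\Nc_b(s):=\int\varrho_s\log(b+\sqrt s\,\varrho_s)\,dx$. Then, with $C=C(n,c_0,C_0)$,
\[
\Nc_b(s_1)\le\Nc_b(s_2)+C\int\varrho\,dx+Cs_2\int h\,dx\qquad\text{for all }0<s_1<s_2 .
\]
\end{Theorem}
\begin{proof}
1. \textbf{Dissipation.} We may assume $\varrho\not\equiv0$. Let $A:=S_s/\varrho_s$ and $\xi:=\nabla\log\varrho_s$. Then $|A|\le C_0$, $\tr(PA)\ge c_0$ and $|\dv S_s|^2\le\varrho_sh_s$. From $\partial_sA=\Delta A+2(\xi\cdot\nabla)A$ we get $\frac d{ds}\int|A|^2\varrho_s=-2\int|\nabla A|^2\varrho_s$. Since $\dv S_s=\varrho_s(\dv A+A\xi)$, the quantity $\mathcal R(s):=\int(|\nabla A|^2+|A\xi|^2)\varrho_s$ satisfies
\[
\int_{s_1}^{s_2}\mathcal R\,ds\le C\int\varrho\,dx+2s_2\int h\,dx .
\]
It remains to show $-\Nc_b'\le C\mathcal R$.

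2. \textbf{An approximate normal.} The two smallest singular values of $A$ add up to at least $c_0$. Hence, where the least eigenvalue $\ell$ of $A^\top A$ is below $c_0^2/8$, it is simple with a uniform gap. There its unit eigenvector $\nu$ is locally a smooth function of $A$, and $|\xi-(\xi\cdot\nu)\nu|\le C|A\xi|$. Let $N:=\zeta(\ell)\nu$, where $0\le\zeta\le1$ is smooth, equals $1$ near $0$ and vanishes on $[c_0^2/9,\infty)$. Where $\zeta(\ell)\ne1$ we have $|\xi|\le C|A\xi|$. Using $\partial_i\nu\perp\nu$ we obtain
\begin{equation}\label{normal}
|\nabla N|\le C|\nabla A|,\qquad|\xi|^2-(N\cdot\xi)^2\le C|A\xi|^2,\qquad|\partial_iN\cdot\xi|\le C|\nabla A||A\xi| .
\end{equation}
The field $N$ is defined up to sign, but the expressions below are even in $N$. In particular $Y:=N\dv N-(N\cdot\nabla)N$ is globally smooth, and $\dv Y=(\dv N)^2-\tr\big((\nabla N)^2\big)$ is bounded by $C|\nabla A|^2$.

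3. \textbf{Derivative of the entropy.} Let $p:=\sqrt s\varrho_s^2/(b+\sqrt s\varrho_s)\in[0,\varrho_s]$. Direct computation gives
\[
-\Nc_b'=\int\nabla p\cdot\xi-\frac p{2s}\,dx,\qquad\nabla p=\vartheta\varrho_s\xi,\qquad p\,\xi=\nabla\tilde p,
\]
where $\vartheta=1-b^2/(b+\sqrt s\varrho_s)^2\in[0,1]$ and $\tilde p=\int_0^{\varrho_s}\frac{\sqrt s\,t}{b+\sqrt s\,t}dt\in[0,\varrho_s]$. By \eqref{normal} and integration by parts,
\begin{align*}
\int\nabla p\cdot\xi&\le\int(\nabla p\cdot N)(N\cdot\xi)+C\mathcal R\\
&=-\int p\,N\cdot(\nabla\xi)N-2\int p\,\big((N\cdot\nabla)N\big)\cdot\xi+\int\tilde p\,\dv Y+C\mathcal R .
\end{align*}
The second and third integrals are bounded by $C\mathcal R$. The function $e^{|x|^2/4s}\varrho_s(x)$ is the Laplace transform of a positive measure on $\R^n$, hence log-convex. Thus $\nabla\xi\ge-\Id/(2s)$, and the first term is at most $\int p/(2s)$.
\end{proof}

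The operator $\Lc$ does not regularize, so we introduce two smoothed versions of $u$. Let $K_1$ be the compactly supported radial solution of $-\Delta K_1=\|J\|_{L^1}\delta_0-J$, given by $K_1'(r)=-|\partial B_r|^{-1}\int_{|z|>r}J$. Then $0\le K_1\in W^{1,1}(\R^n)$, $\int K_1=1$, and $\hat K_1\ge0$ is the function in \eqref{mono}. With $K:=\lambda_\eps^{-n}K_1(\cdot/\lambda_\eps)$, $a:=\lambda_\eps^{-2}\|J\|_{L^1}$ and $k:=J_{\lambda_\eps}/a$ we have
\[
\Lc u=a(u-k*u)=-\Delta(K*u).
\]
We define
\begin{equation}\label{reg}
U:=K*u,\qquad g(s):=as+f'(s),\qquad\tilde u:=g^{-1}(a\,k*u),\qquad F:=\nabla\tilde u .
\end{equation}
For small $\eps$, \ref{A2} and \ref{A3} give $ca\le g'\le Ca$ on $I$ and $aI\subseteq g(I)$. So $\tilde u$ is an $I$-valued $C^1$-function with $|F|\le C/\lambda_\eps$. Moreover $w=g(u)-g(\tilde u)$, which yields
\begin{equation}\label{close}
|u-\tilde u|\le C\lambda_\eps^2|w|,\qquad\tilde w:=\Lc\tilde u+f'(\tilde u)=a\,k*(u-\tilde u),\qquad[\tilde w]\le C[w].
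\end{equation}

\begin{Lemma}[\textbf{Weighted Estimates}]\label{weighted}
For large $R$ and small $\eps$ there is $C$, independent of $R$, $\eps$ and $u$, such that
\[
[u-U]\le C\lambda_\eps^2\sqrt m,\qquad[\nabla U]^2+[D^2U]^2+[F]^2+\ol{e(u)}\le Cm .
\]
\end{Lemma}
\begin{proof}
On $I$, the potential $f(s)$ is comparable to $(1-s^2)^2$ and $|f'(s)|\le C|1-s^2|$. Hence $[1-u^2]+[\Lc u]\le C\sqrt m$. We argue at the origin and set $\psi:=\sqrt\omega$.

The symbol $1-\hat k+\hat K$ is bounded below by a positive constant independent of $\eps$. Commuting $\psi$ with $k*$ or $K*$ costs at most $CR^{-1}\|\psi q\|_{L^2}$. For large $R$, Plancherel's theorem therefore gives
\[
[q]\le C[q-k*q]+C[K*q]\qquad\text{for bounded }q .
\]
Take $q=u-U$. Then $q-k*q=a^{-1}(\Lc u-K*\Lc u)$. Writing $\delta_0-K=-\lambda_\eps^2\Delta K^\sharp$, with $K^\sharp$ constructed like $K$, we also have $K*q=\lambda_\eps^2K^\sharp*\Lc u$. This proves the first estimate, and thus $[1-U^2]+[\Delta U]\le C\sqrt m$.

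Next we integrate the divergences of $D^2U\nabla U-\Delta U\nabla U$, of $U|\nabla U|^2\nabla U$ and of $(U-U^3)\nabla U$ against $\omega$. In the last one we use $1-3U^2=3(1-U^2)-2$. This gives
\begin{align*}
[D^2U]^2&\le[\Delta U]^2+C[D^2U][\nabla U],\\
\big[|\nabla U|^2\big]&\le C[D^2U]+C[\nabla U],\\
[\nabla U]^2&\le C[1-U^2]\big(\big[|\nabla U|^2\big]+[\Delta U]+[\nabla U]\big).
\end{align*}
It follows that $[\nabla U]^2\le C\sqrt m(\sqrt m+[\nabla U])$, which bounds $\nabla U$ and $D^2U$. The bound for $F$ follows from $\|\nabla k\|_{L^1}\le C/\lambda_\eps$ and
\begin{equation}\label{Fformula}
F=\frac a{g'(\tilde u)}\big(k*\nabla U+\nabla k*(u-U)\big).
\end{equation}
Finally, splitting $u=\tilde u+(u-\tilde u)$, the nonlocal part of $\ol{e(u)}$ is at most $C[F]^2+C\lambda_\eps^{-2}[u-\tilde u]^2\le Cm$.
\end{proof}

We define the stress tensor
\begin{align*}
T:={}&\big(f(\tilde u)+F\cdot K*F\big)\Id-F\otimes K*F\\
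&+\frac12\int\nabla K(z)\otimes z\int_0^1F(\cdot+sz)\cdot F(\cdot+(s-1)z)\,ds\,dz
\end{align*}
and its smoothed version $S:=\ol T+\ol{w^2}\,\Id$.

\begin{Theorem}[\textbf{Stress Tensor}]\label{stress}
We have $\dv T=\tilde wF$. If $R$ is large, then for all orthogonal projections $P$ of rank two
\[
\ol{|T|}+|S|\le Cm,\qquad\tr(PS)\ge cm,\qquad|\dv S|^2\le Cm\,\ol{w^2}.
\]
\end{Theorem}
\begin{proof}
By mollification it suffices to check the identity for smooth $\tilde u$. The first line of $T$ has divergence $\tilde wF+(F\cdot\partial_iK*F)_i$. In the second line $z\cdot\nabla$ acts as $\frac d{ds}$, so its divergence is $\frac12\int\nabla K(z)\,F\cdot(F(\cdot+z)-F(\cdot-z))\,dz=-(F\cdot\partial_iK*F)_i$. The first and third estimates now follow from Lemma \ref{weighted} and \eqref{close}.

Each quadratic term in $\ol T(0)$ is an integral of a product of two values of $F$, at points within bounded distance of the argument of $\omega$. We replace $\omega$ by the product of the values of $\sqrt\omega$ at these two points. The error is at most $C[F]^2/R$. With $G:=\sqrt\omega F$ and $(Pz\cdot\nabla K)^\wedge=-2\hat K-P\xi\cdot\nabla\hat K$, Plancherel's theorem gives
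\[
\tr(P\ol T)\ge2\ol{f(\tilde u)}+\frac1{(2\pi)^n}\int\hat K\big(|\hat G|^2-|P\hat G|^2\big)-\frac12(P\xi\cdot\nabla\hat K)|\hat G|^2\,d\xi-\frac CRm .
\]
The integrand is non-negative by \eqref{mono}. By \eqref{close}, $\ol{f(\tilde u)}+\ol{w^2}\ge cm$ with $c$ independent of $R$. The second estimate follows for large $R$.
\end{proof}

From now on $R$ is fixed. By Theorem \ref{stress}, Theorem \ref{entropy} applies to the triple
\begin{equation}\label{triple}
\eps^{-1}m(x/\eps),\qquad\eps^{-1}S(x/\eps),\qquad h=C\eps^{-3}\ol{w^2}(x/\eps),
\end{equation}
for which $\int\varrho\,dx=\av m$ and $\int h\,dx=CD_\eps(c)$.

\subsection{Results for the Stationary Equation}
Let $\Xc$ be the set of measurable maps $\R^n\to I$ with the weak-$*$ topology. It is compact and metrizable. Let $\Xc_0\subset\Xc$ be the set of solutions of
\[
\Lc_\lambda u+f'(u)=0\quad\text{in }\R^n,\qquad\text{where }\Lc_0:=-\Delta,
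\]
and let $\Xc_*:=\Xc_0\setminus\{\pm1\}$. For $u\in\Xc_0$, the symbols $g$, $e(u)$ and $T(u)$ refer to the limit ratio $\lambda$. For $\lambda=0$ this means $e(u)=\frac12|\nabla u|^2+f(u)$ and $T(u)=e(u)\Id-\nabla u\otimes\nabla u$.

The set $\Xc_0$ is compact in $C^1_{\rm loc}$, by elliptic regularity or because $u=g^{-1}(J_\lambda*u)$. The supremum and the infimum of $u\in\Xc_0$ are attained by limits of translates. Evaluating the equation at these extrema shows that $|u|\le1$, and that $\inf|u|<1-\delta$ for $u\in\Xc_*$. We set $Z(u):=\{|u|\le1-\delta\}$.

\begin{Lemma}[\textbf{Optimal Profile}]\label{profile}
There is $\theta\in C^1(\R)$ with $\theta(\pm\infty)=\pm1$, $\theta'>0$ and $1-|\theta(\rho)|+\theta'(\rho)\le Ce^{-c|\rho|}$, such that $\theta_{\nu,\rho}(y):=\theta(\nu\cdot y+\rho)$ belongs to $\Xc_*$ for all $\nu\in\mathbb S^{n-1}$ and $\rho\in\R$. With $\sigma:=\int e(\theta_{\nu,\rho})(0)\,d\rho$,
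\begin{equation}\label{planarstress}
\int_\R T(\theta_{\nu,\rho})(0)\,d\rho=\sigma(\Id-\nu\otimes\nu).
\end{equation}
\end{Lemma}
\begin{proof}
For $\lambda=0$ this is classical. Let $\lambda>0$ and let $j$ be the one-dimensional marginal of $J_\lambda$, which is positive near $0$. By Alberti, Bellettini \cite{AB}, the one-dimensional energy has a non-decreasing minimizer $\theta$ among functions with limits $\pm1$ at $\pm\infty$. It solves $g(\theta)=j*\theta$. Hence $\theta\in C^1$ and $g'(\theta)\theta'=j*\theta'=j'*\theta$. The zero set of $\theta'$ is therefore open and closed, so it is empty. Choose $c>0$ with $\int j(s)(e^{cs}-1)\,ds\le\gamma$. For large $C$, the equation excludes a positive maximum of $1+\theta-Ce^{c\rho}$. This gives the decay at $-\infty$, and $+\infty$ is treated in the same way.

The matrix on the left of \eqref{planarstress} is symmetric, since $\nabla K(z)$ is parallel to $z$. It annihilates $\nu$, because $T\nu$ is constant in $\rho$ by $\dv T=0$, and decays. Let $Q:=\iint K(z)\theta'(\rho+z\cdot\nu)\theta'(\rho)\,d\rho\,dz$. By Plancherel's theorem, $Q/2$ is the nonlocal part of $\sigma$. Let $\tau\perp\nu$. Integrating by parts in $z$ in the direction $\tau$, we see that the transposed matrix maps $\tau$ to $(\int f(\theta)+Q-Q/2)\tau=\sigma\tau$.
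\end{proof}

We call the solutions $\theta_{\nu,\rho}$ \emph{planar}. The next lemma adapts the sliding argument of \cite{Savin}. The information at a contact point is used as in the nonlocal ABP estimate of \cite{CS}.

For $p\in\R^n$ and $L\ge1$ let $d(y):=\sqrt{1+|y-p|^2}-L$. Then
\begin{equation}\label{residual}
\big|\Lc_\lambda\theta(\pm d)+f'(\theta(\pm d))\big|\le\frac{Ce^{-c|d|}}{d+L}\le\frac{C_1}L .
\end{equation}
For $\lambda=0$ this is a direct computation. For $\lambda>0$, write $y-p=|y-p|\nu$ and compare with a planar solution, using $|d(y+z)-d(y)-\nu\cdot z|\le C/(d(y)+L)$ on the support of $J_\lambda$. With $C_2:=\max\{1,2C_1/\gamma\}$, the \emph{barriers with centre $p$} are
\[
\Phi^\pm_{p,L}:=\theta(\pm d)\pm C_2/L,\qquad L\ge L_0:=C_2/\delta .
\]
A barrier \emph{touches} $u$ at $y$ if $\pm(\Phi^\pm_{p,L}-u)\ge0$ on $\R^n$ with equality at $y$.

\begin{Lemma}[\textbf{Contact Sets}]\label{contact}
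There are $r_0,r_1,C>0$ with the following properties. For $u\in\Xc_*$, let $\Cc(u)$ be the set of centres of barriers that touch $u$ at a point of $\ol{B_{r_0}(0)}$.
\begin{enumerate}
\item The set $\{(u,p):p\in\Cc(u)\}$ is closed, and $|\Cc(u)\cap B_r(0)|\le Cr\,\ol{f(u)}(0)$ for $r\ge1$.
\item If $\Cc(u)$ is unbounded, then $u$ is planar.
\item If $r_1<\dist(0,Z(u))\le r$, then a barrier with centre $0$ touches $u$ at a point of $B_{r+C}(0)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We treat $\Phi=\Phi^+_{p,L}$; the other sign is analogous. At a contact point $y$,
\begin{equation}\label{touch}
0\ge\Lc_\lambda(\Phi-u)(y)\ge f'(u(y))-f'(u(y)-C_2/L)-C_1/L .
\end{equation}
By the choice of $C_2$, the interval $[\theta(d(y)),u(y)]$ must meet $(-1+2\delta,1-2\delta)$. Its length is at most $\delta$. Hence $y\in Z(u)$ and $|d(y)|\le C$, that is, $\big||y-p|-L\big|\le C$.

\emph{Ad 1.} The last bound implies closedness. It also follows that $\ol{f(u)}(0)\ge c$ whenever $\Cc(u)\neq\emptyset$. We claim that $\|\Phi-u\|_{L^1(B)}\le C/L$ for a fixed annulus $B$ around $0$. If $\lambda>0$, then $J$ is continuous away from $0$, and we choose $B$ and $r_0$ such that $J_\lambda(y-z)\ge c$ for $z\in B$ and $|y|\le r_0$. The claim follows because $J_\lambda*(\Phi-u)(y)\le C/L$ by \eqref{touch}. If $\lambda=0$, it follows with $r_0=1$ from Harnack's inequality and $|\Delta(\Phi-u)|\le C(\Phi-u)+C/L$.

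By symmetry, $\int_Bz\,\Phi(z)\,dz=-tp/|p|$ for some $t$. For large $|p|$ we have $t\ge c$, since on $B$ the barrier is close to $\theta_{-p/|p|,\rho}$ with $|\rho|\le C$. The vector $\xi:=\int_Bz\,u(z)\,dz$ does not depend on $p$ and satisfies $|\xi+tp/|p||\le C/|p|$. Thus $\Cc(u)$ lies within bounded distance of $\R\xi$, which gives the volume bound.

\emph{Ad 2.} As $|p|\to\infty$, a subsequence of the barriers converges to a planar solution that touches $u$ from one side. For $\lambda=0$ the strong maximum principle shows that they coincide. For $\lambda>0$, if they agree at $y$, then the equation forces them to agree on $y+\{J_\lambda>0\}$. Applying this twice shows that the coincidence set is open, so it is $\R^n$.

\emph{Ad 3.} Suppose $u(0)<0$; otherwise use $\Phi^-$. We have $\Phi^+_{0,L_0}>-1+\delta$ everywhere, and $\Phi^+_{0,L_0}>1$ outside $B_{r_1}(0)$ if $r_1$ is large. So $\Phi^+_{0,L_0}>u$. For $L=r+C$ we have $\Phi^+_{0,L}<-1+\delta\le u$ at a point of $Z(u)$. Since the barriers exceed $1$ near infinity, contact occurs for some intermediate $L$.
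\end{proof}

\subsection{Results on Varifolds}
We use Allard's rectifiability theorem \cite[5.5]{All72}: an $(n-1)$-varifold with bounded first variation and $\limsup_{r\to0}r^{1-n}\|V\|(B_r(x))>0$ for $\|V\|$-a.e.~$x$ is rectifiable. We also need a form of his constancy lemma \cite{All86}.

\begin{Lemma}\label{constancy}
Let $B$ be the unit ball of $\R^{n-1}$, let $N_i:B\to\N_0$ be measurable, and let $\Sigma_i$ be matrix fields with $\Sigma_i$ and $\dv\Sigma_i$ bounded in $L^1(B)$. If $\|\Sigma_i-N_i\Id\|_{L^1(B)}\to0$ and $\Sigma_i\to\Theta\,\Id$ in distributions for a constant $\Theta$, then $\Theta\in\N_0$.
\end{Lemma}
\begin{proof}
For $\zeta\in C_c^\infty(B)$ we have
\[
\zeta N_i=\Delta^{-1}\dv\big(\dv(\zeta\Sigma_i)\big)+\Delta^{-1}\dv\dv\big(\zeta(N_i\Id-\Sigma_i)\big).
\]
The first term is precompact in $L^1_{\rm loc}$. The second tends to $0$ in distributions and, by the weak $(1,1)$ estimate for singular integrals, in measure. Hence $\zeta N_i\to\zeta\Theta$ in measure.
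\end{proof}

\section{Properties of Sequences with Bounded Energy and Dissipation}\label{secstatic}
Let $c_\eps$ be as in Theorem \ref{static}. We write $u_\eps$ for the stretched functions and omit the index on $w,m,F,T,S$. Thus $\av m\le C$ and $\av{w^2}\le C\eps^2$. We pass to subsequences without relabelling.

\subsection{The Distribution of Blow-Ups}
A \emph{blow-up sequence with limit} $(x,u)\in\T^n\times\Xc$ consists of points $y_\eps$, for a subsequence of $\eps$, such that $\eps y_\eps\to x$, $u_\eps(y_\eps+\cdot)\to u$ in $\Xc$ and $\ol{w^2}(y_\eps)\to0$.

\begin{Lemma}[\textbf{Blow-Ups}]\label{blowup}
The limit of a blow-up sequence satisfies $u\in\Xc_0$. After translating $y_\eps$ to the origin we have, locally uniformly,
\begin{gather*}
[u_\eps-u]+[\tilde u_\eps-u]+[F-\nabla u]\to0,\\
m\to\ol{f(u)},\qquad\ol{e(u_\eps)}\to\ol{e(u)},\qquad S\to\ol{T(u)}.
\end{gather*}
\end{Lemma}
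\begin{proof}
If $\lambda>0$, then $J_{\lambda_\eps}*u_\eps$, and hence $\tilde u_\eps$, converges in $C^1_{\rm loc}$. If $\lambda=0$, Lemma \ref{weighted} and $m\le C+\ol{w^2}$ show that $U$ is bounded in $H^2_{\rm loc}$ and that $u_\eps-U=O(\lambda_\eps^2)$ in $L^2_{\rm loc}$. In both cases \eqref{close} and \eqref{Fformula} give $u_\eps,\tilde u_\eps\to u$ and $F\to\nabla u$ in $L^2_{\rm loc}$, and $u$ solves the limit equation. The tails are controlled by
\[
\int_{|z|>L}\omega|F|^2\,dz\le C\int_{|z|>L-1}\omega\,m\,dz\le\frac CL+C\,\ol{w^2}(0),
\]
where we used $\omega*\omega\le2\omega$. This proves the first line. The quadratic terms in $T$ and $e(\tilde u_\eps)$ are integrals of $F(\cdot+\lambda_\eps z)\otimes F(\cdot+\lambda_\eps z')$ against fixed finite measures with compact support. Together with $\lambda_\eps^{-1}[u_\eps-\tilde u_\eps]\to0$, this gives the second line.
\end{proof}

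We record the statistics of the blow-ups in a two-scale Young measure, following the idea of Alberti, M\"uller \cite{AM}.

\begin{Lemma}[\textbf{Blow-Up Measure}]\label{young}
Along a subsequence there is a measure $\Lambda$ on $\T^n\times\Xc_*$, invariant under translations of $u$ and with $\int\ol{f(u)}(0)\,d\Lambda<\infty$, such that the following holds. Let $q_\eps$ be periodic with $|q_\eps|\le Cm$, and let $q$ be a Borel function with $\limsup q_\eps(y_\eps)\le q(x,u)$ for every blow-up sequence with limit $(x,u)\in\T^n\times\Xc_*$. Then
\begin{equation}\label{limit}
\limsup_{\eps\to0}\av{q_\eps}\le\int q\,d\Lambda .
\end{equation}
\end{Lemma}
\begin{proof}
Let $\Pi$ be a weak-$*$ limit of the images of $\eps^{n-1}m\,dy$ under the map $y\mapsto(\eps y,u_\eps(y+\cdot))\in\T^n\times\Xc$.

1. \textbf{The pure phases carry no mass.} There are periodic, uniformly Lipschitz functions $u^\flat$ with $\av{|u_\eps-u^\flat|^2}\to0$. For $\lambda>0$ take $u^\flat=\tilde u_\eps$. For $\lambda=0$ take $u^\flat=(1-\Delta)^{-1}(U-f'(u_\eps))=U-(1-\Delta)^{-1}w$ and use Lemma \ref{weighted}.

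For large $r$ let $\zeta:=\min\{1,(r^{-1}\dist(\cdot,\{u^\flat\le1-\delta\})-1)_+\}$, and let $v:=u_\eps-1$. On $\{u^\flat>1-\delta\}$ we have
\[
v^2\le Cf(u_\eps)+C|u_\eps-u^\flat|^2,\qquad cv^2\le f'(u_\eps)v+C|u_\eps-u^\flat|^2 .
\]
For values at two points we have $(v_1-v_2)(\zeta_1^2v_1-\zeta_2^2v_2)\ge-v_1v_2(\zeta_1-\zeta_2)^2$. This gives $\av{\zeta^2v\,\Lc v}\ge-Cr^{-2}$. Testing $\Lc v+f'(u_\eps)=w$ with $\zeta^2v$, we obtain $\limsup\av{\zeta^2v^2}\le Cr^{-2}$. The same holds for the other phase. With $Z^\flat:=\{|u^\flat|\le1-\delta\}$ and $\int_{|z|>r}\omega\le C/r$ we conclude that
\[
\limsup_{\eps\to0}\av{m\,1_{\{\dist(\cdot,Z^\flat)\ge3r\}}}\le C/r .
\]
Fix a small $r'>0$. Let $\mathcal K_r$ be the set of $u\in\Xc$ whose mean over some ball of radius $r'$, centred in $\ol{B_{3r}(0)}$, has modulus at most $1-\delta/2$. It is closed and does not contain $\pm1$. If $\dist(y,Z^\flat)<3r$, then $u_\eps(y+\cdot)\in\mathcal K_r$ unless $\int_{B_{4r}(y)}|u_\eps-u^\flat|^2\ge c$. The set $E$ of these exceptional points satisfies $\av{m1_E}\le C\av{1_E}+\av{w^2}\to0$. Hence $\Pi(\T^n\times\{\pm1\})\le C/r$ for all large $r$, so this mass vanishes.

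2. \textbf{Proof of \eqref{limit}.} Add the bounded coordinates $\ol{w^2}/m$ and $q_\eps/m$ to the map above, and take a limit of the image measures along a subsequence realizing the upper limit. The third coordinate vanishes on the support of the limit, since $\av{w^2}\to0$. As $m\le C+\ol{w^2}$, every point of this support comes from a blow-up sequence. By Lemma \ref{blowup} and Step 1, $\Pi$ is carried by $\T^n\times\Xc_*$, and the fourth coordinate is a.e.~at most $q(x,u)/\ol{f(u)}(0)$. So \eqref{limit} holds for $\Lambda:=\Pi/\ol{f(u)}(0)$.

3. \textbf{Invariance.} Let $\Phi\in C(\T^n\times\Xc)$ vanish near $\T^n\times\{\pm1\}$. If $m(y_\eps)\to0$, Lemma \ref{blowup} shows that all limits of $u_\eps(y_\eps+\cdot)$ are $\pm1$. Hence $|\Phi(\cdot,u_\eps(y+\cdot))|\le Cm(y)$ for small $\eps$. We can therefore apply \eqref{limit}, with both signs, to the two sides of
\[
\av{\Phi(\eps y,u_\eps(y+z+\cdot))}=\av{\Phi(\eps y-\eps z,u_\eps(y+\cdot))}.
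\]
This proves the invariance.
\end{proof}

\subsection{One-Dimensionality}
\begin{Theorem}[\textbf{Almost Every Blow-Up is Planar}]\label{planar}
There is a finite measure $V$ on $\T^n\times\mathbb S^{n-1}$ such that
\[
\int q\,d\Lambda=\int\!\!\int_\R q(x,\theta_{\nu,\rho})\,d\rho\,dV(x,\nu)\qquad\text{for all Borel functions }q\ge0 .
\]
In particular, the hypothesis on $q$ in Lemma \ref{young} needs to be checked only for planar limits.
\end{Theorem}
\begin{proof}
Let $\Lambda'$ be the restriction of $\Lambda$ to the non-planar solutions. It is translation invariant. Let $\Ac_r:=\{(x,u):\dist(0,Z(u))\le r\}$. These sets have finite measure, since $\ol{f(u)}(0)$ is bounded below on each of them.

1. \textbf{Non-planar interfaces have small neighbourhoods.} Let $(x,u)\in\Ac_r\setminus\Ac_{r_1}$ and let $y_0$ be the contact point from Lemma \ref{contact}.3. Then $-y\in\Cc(u(y+\cdot))\cap B_{r+C}(0)$ for all $y\in B_{r_0}(y_0)$. Fubini's theorem and the invariance give
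\[
|B_{r_0}|\,\Lambda'(\Ac_r\setminus\Ac_{r_1})\le\int|\Cc(u)\cap B_{r+C}(0)|\,d\Lambda' .
\]
By parts 1 and 2 of Lemma \ref{contact} and dominated convergence,
\begin{equation}\label{small}
\Lambda'(\Ac_r)=o(r)\qquad\text{as }r\to\infty .
\end{equation}

2. \textbf{Density bound.} Apply Theorem \ref{entropy} to \eqref{triple} with $b=1$, $s_1=\eps^2r^2$ and $s_2=1$. This gives $\av{m^r\log(1+rm^r)}\le C$ for $m^r:=e^{r^2\Delta}m$. Let $q_r(u):=r^{-n}\int_{B_r(0)}f(u)$. For $r\ge R$ we have $m^r(y)\ge c\,q_r(u_\eps(y+\cdot))$. For fixed $r$, Lemmas \ref{blowup} and \ref{young} allow us to pass to the limit, and we get
\[
\int q_r\log(1+c\,rq_r)\,d\Lambda\le C\qquad\text{for all }r\ge R .
\]

3. \textbf{Conclusion.} If $y\in Z(u)\cap B_r(0)$, then $(x,u)\in\Ac_r$. We use this and the invariance, and then distinguish $rq_r\le L$ from $rq_r>L$. We find
\[
|B_1|\int_{\Ac_0}f(u(0))\,d\Lambda'\le\int_{\Ac_r}q_r\,d\Lambda'\le\frac Lr\Lambda'(\Ac_r)+\frac C{\log(1+cL)} .
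\]
Letting $r\to\infty$ and then $L\to\infty$, \eqref{small} yields $\Lambda'(\Ac_0)=0$. Since $Z(u)$ has interior points for every $u\in\Xc_*$, countably many translates of $\Ac_0$ cover $\T^n\times\Xc_*$. Hence $\Lambda'=0$.

Thus $\Lambda$ is a measure in the variables $(x,\nu,\rho)$ which is invariant under $\rho\mapsto\rho+\nu\cdot z$ for all $z\in\R^n$. Disintegration with respect to $(x,\nu)$ shows that it has the stated form.
\end{proof}

\subsection{Proof of Theorem \ref{static} (Compactness)}
1. \textbf{Limits of the densities.} Let $\phi\in C(\T^n)$. If $\av{|q_\eps|}\le C$, then $\av{\phi q_\eps}-\av{\phi\,\ol{q_\eps}}\to0$. So Lemmas \ref{blowup} and \ref{young}, Theorem \ref{planar} and \eqref{planarstress} give, with $m_0:=\int f(\theta)$,
\begin{equation}\label{densities}
\begin{aligned}
\av{\phi\,e(u_\eps)}&\to\sigma\int\phi\,d\|V\|,&\av{\phi\,T},\ \av{\phi\,S}&\to\sigma\int\phi\,(\Id-\nu\otimes\nu)\,dV,\\
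\av{\phi\,m}&\to m_0\int\phi\,d\|V\|,&\av{\phi\,F\otimes F}&\to\frac\sigma\kappa\int\phi\,\nu\otimes\nu\,dV .
\end{aligned}
\end{equation}
Let $\Psi(s):=\int_0^s\sqrt f$. The functions $\Psi(\tilde u_\eps(\cdot/\eps))$ are bounded in $W^{1,1}(\T^n)$, and in the same way their gradients converge to the measure $(\Psi(1)-\Psi(-1))\int\nu\,dV(\cdot,\nu)$. Hence $c_\eps\to c\in BV(\T^n;\{\pm1\})$ in $L^1$ along a subsequence, and $|\nabla c|\le2\|V\|$.

\medskip\noindent
2. \textbf{First variation.} Let $X\in C^1(\T^n;\R^n)$. By Theorem \ref{stress} and \eqref{close},
\[
-\eps\av{T:\nabla X}=\av{\tilde w\,X\cdot F}=\av{(u_\eps-\tilde u_\eps)\,X\cdot a\,k*F}+O(\eps^2).
\]
Here $a\,k*F=g'(\tilde u_\eps)F-a\nabla k*(u_\eps-\tilde u_\eps)$ and $|g'(\tilde u_\eps)(u_\eps-\tilde u_\eps)-w|\le C|u_\eps-\tilde u_\eps|^2$. By \eqref{close} and $|F|\le C/\lambda_\eps$, the right-hand side equals $\av{w\,X\cdot F}+O(\eps^2)$. Therefore
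\begin{equation}\label{firstvar}
\eps^{-1}\av{w\,X\cdot F}\to-\sigma\,\delta V(X).
\end{equation}
By \eqref{densities} and the Cauchy-Schwarz inequality, $V$ has mean curvature $H\in L^2(\|V\|)$. From
\begin{equation}\label{dual}
\eps^{-2}w^2\ge2\eps^{-1}w\,X\cdot F-(X\cdot F)^2
\end{equation}
we get $\liminf D_\eps(c_\eps)\ge\sigma\int(2H\cdot X-|X|^2/\kappa)\,d\|V\|$. Letting $X\to\kappa H$ proves the inequality in the theorem.

\medskip\noindent
3. \textbf{Rectifiability.} Let $\mathcal D$ be a weak-$*$ limit of the measures $h\,dx$ from \eqref{triple}. In this step $B_r$ is the closed ball around a point $x_0$. Let $\zeta$ be a smooth cutoff with $1_{B_{r/2}}\le\zeta\le1_{B_r}$ and $|\nabla\zeta|\le C/r$. If we multiply the first two fields in \eqref{triple} by $\zeta^2$, Theorem \ref{entropy} applies with $h$ replaced by $2\zeta^2h+C|\nabla\zeta|^2\varrho$. We take $s_1=\eps^2$ and $s_2=r^2$. With $M:=m_0\int\zeta^2d\|V\|$ we have
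\[
\limsup\Nc_b(r^2)\le M\log(b+Cr^{1-n}M).
\]
On the other hand $\Nc_b(\eps^2)=\av{z\log(b+z)}$, where $z:=e^{\Delta}(\zeta^2m)\le Cm$. The negative part of $z\log(b+z)$ is at most $\min\{C_bm,Cm^{2/3}\}$, and it tends to $0$ along blow-up sequences with $x\notin B_r$. Since $\ol{f(\theta_{\nu,\rho})}(0)\le C/(1+\rho^2)$, \eqref{limit} gives $\liminf\Nc_b(\eps^2)\ge-C\|V\|(B_r)$, with $C$ independent of $b$. Letting $b\to0$ we arrive at
\begin{equation}\label{lower}
M\log(Cr^{1-n}M)\ge-C\|V\|(B_r)-Cr^2\mathcal D(B_r).
\end{equation}
For $\|V\|$-a.e.~$x_0$, differentiation of measures gives $r^n+\mathcal D(B_r)\le C(x_0)\|V\|(B_r)$ for small $r$. In particular there are radii $r\to0$ with $\|V\|(B_r)\le2^{n+1}\|V\|(B_{r/2})\le CM$. For these radii \eqref{lower} yields $M\ge cr^{n-1}$. By Allard's theorem, $V$ is rectifiable.

\medskip\noindent
4. \textbf{Integrality.} At $\|V\|$-a.e.~point, $V$ has a tangent plane with some multiplicity $\Theta$, and $\mathcal D(B_r)\le Cr^{n-1}$. Choose coordinates in which this point is $0$ and the plane is $\{x_n=0\}$. Let $Q_r:=\{|x'|\le r,\,|x_n|\le r\}$ and $S_\theta(\rho):=\ol{T(\theta_{e_n,\rho})}(0)$. Given a small $\iota>0$, choose $L$ with $\int_{|\rho|>L/2}|S_\theta|\le\iota$. Call $y$ \emph{central} if $|\eps y_n|<r/2$ and, for one of the two signs,
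\[
\int_{-3L}^{3L}|S(y+\rho e_n)-S_\theta(\pm\rho)|\,d\rho<\iota .
\]
Call $y$ \emph{bad} if its vertical line contains no central point within distance $L$ of $y$.

Consider a blow-up sequence with limit $(x,\theta_{\nu,\rho})$, where $|x_n|<r/2$, $|\rho|\le L/2$, and $\nu$ is close to $\pm e_n$ in terms of $\iota$ and $L$. By Lemma \ref{blowup}, $y_\eps\mp\rho e_n$ is eventually central, so $y_\eps$ is not bad. The pairs $(x,\nu)$ with $x\in Q_r$ that violate these conditions have $V$-measure $o(r^{n-1})$. Hence \eqref{limit} gives
\begin{equation}\label{bad}
\limsup_{\eps\to0}\av{|S|\,1_{\rm bad}\,1_{Q_r}}\le C\iota r^{n-1}+o(r^{n-1}).
\end{equation}

For $\xi$ in the unit ball of $\R^{n-1}$, consider the vertical line $\{\eps y'=r\xi\}$. On it, choose a set of central points with mutual distances greater than $2L$ and of maximal cardinality $N(\xi)$. The function $N$ is lower semicontinuous. Let $\zeta\in C_c^1((-1,1);[0,1])$ equal $1$ on $[-\frac34,\frac34]$, let $S'$ be the upper left $(n-1)\times(n-1)$ block of $S$, and define
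\[
\Sigma(\xi):=\frac1\sigma\int\zeta(\eps y_n/r)\,S'(r\xi/\eps,y_n)\,dy_n .
\]
The intervals of radius $L$ around the chosen points are disjoint, and by \eqref{planarstress} each contributes $\Id+O(\iota)$. Every other point is bad, or has distance between $L$ and $3L$ from a chosen point. Consequently
\[
|\Sigma-N\Id|\le C\iota N+C\int\zeta|S|1_{\rm bad}\,dy_n,\qquad N\le C\int\zeta|S|\,dy_n .
\]
Let $\eps\to0$ and then $r\to0$. By \eqref{bad}, the upper limit of $\|\Sigma-N\Id\|_{L^1}$ is at most $C\iota$. By \eqref{densities}, $\Sigma\to\Theta\,\Id$ in distributions, with bounded $L^1$-norm. By Theorem \ref{stress},
\[
\limsup_{\eps\to0}\|\dv\Sigma\|_{L^1}\le Cr^{2-n}\big(\|V\|(Q_r)\,\mathcal D(Q_r)\big)^{1/2}+Cr^{1-n}\|V\|(Q_r)\le C .
\]
Lemma \ref{constancy} applies to a diagonal sequence with $\iota\to0$ and shows that $\Theta$ is an integer.\hfill$\square$

\section{Proof of Theorem \ref{main} (Convergence)}\label{secmain}
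With a view to Section \ref{secKac}, we consider arbitrary paths $c_\eps\in H^1(0,T_0;L^2(\T^n))$ with values in $I$. We write $u$ for the stretched function and $\dot u:=\partial_tu$, and we assume
\begin{equation}\label{paths}
\sup_t\av{e(u)}+\int_0^{T_0}\eps^2\av{\dot u^2}+\eps^{-2}\av{w^2}\,dt\le C .
\end{equation}
We say that periodic vector fields $\Xi=\Xi_\eps(y,t)$ \emph{have profile} $\chi\in L^2(\R)$ if $[\Xi]^2\le Cm$ and if, for every fixed $t$ and every blow-up sequence with limit $(x,\theta_{\nu,\rho})$, the fields $\Xi(y_\eps+\cdot,t)$ converge in $[\,\cdot\,](0)$ to $y\mapsto\chi(\nu\cdot y+\rho)\nu$. By Lemma \ref{blowup}, $F$ has profile $\theta'$.

\begin{Proposition}[\textbf{Limits of Paths}]\label{pathlimit}
Assume \eqref{paths}. Along a subsequence, assertions 1 and 2 of Theorem \ref{main} hold on $[0,T_0]$, and there is a normal field $v\in L^2(d\|V_t\|dt)$ with the following properties. Let $X\in C^1$ and $\phi\in C^2$ on $\T^n\times[0,T_0]$, let $0\le t_1<t_2\le T_0$, and let $\Xi$ have profile $\chi$, where $\chi=\theta'$ if $\lambda=0$. Write $\iint$ for $\int_{t_1}^{t_2}\!\int\cdot\;d\|V_t\|dt$. Then
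\begin{align}
\int_{t_1}^{t_2}\eps^{-1}\av{w\,X\cdot F}\,dt&\to\sigma\iint H\cdot X,\label{pa}\\
\int_{t_1}^{t_2}\av{\phi\,(X\cdot\Xi)^2}\,dt&\to\|\chi\|_{L^2}^2\iint\phi\,(X\cdot\nu)^2,\label{pb}\\
-\int_{t_1}^{t_2}\eps\av{\dot u\,X\cdot\Xi}\,dt&\to(\chi,\theta')_{L^2}\iint v\cdot X,\label{pc}\\
\int_{t_1}^{t_2}\av{\phi\,w\dot u}\,dt&\to\int\phi\,d\mu_t\Big|_{t_1}^{t_2}-\sigma\iint(\partial_t\phi+v\cdot\nabla\phi).\label{pd}
\end{align}
\end{Proposition}
\begin{proof}
1. \textbf{Local energy identity.} By the symmetry of $J$,
\begin{equation}\label{local}
\frac d{dt}\av{\phi\,e(u)}=\av{\partial_t\phi\,e(u)}+\av{\phi\,w\dot u}-\av{\dot u\,\mathcal B_\phi u},
\end{equation}
where
\[
\mathcal B_\phi u(y):=\frac12\int J_{\lambda_\eps}(z)\big(\phi(\eps y+\eps z)-\phi(\eps y)\big)\big(u(y+z)-u(y)\big)\,dz .
\]
Taylor's formula gives $\mathcal B_\phi u=\eps\nabla\phi\cdot\mathcal Gu+O(\eps^2\sqrt{e(u)})$, with
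\[
\mathcal Gu:=\frac12\int J_{\lambda_\eps}(z)\,z\,\big(u(\cdot+z)-u\big)\,dz,\qquad|\mathcal Gu|^2\le Ce(u).
\]
Thus $\av{\phi\,e(u)}$ is bounded in $W^{1,1}(0,T_0)$. Helly's theorem provides a subsequence along which the energy measures converge for every $t$.

The maps $t\mapsto\Psi(c_\eps(t))\in L^1(\T^n)$ are uniformly $\frac12$-H\"older continuous, since $\|\partial_t\Psi(c_\eps)\|_{L^1}\le C\eps\av{\dot u^2}^{1/2}$. Every interval of length $\iota$ contains a time at which $D_\eps\le C/\iota$. With Theorem \ref{static} it follows that $\{c_\eps(t)\}_\eps$ is precompact in $L^1$ for each $t$. The Arzel\`a-Ascoli theorem now gives assertion 1.

2. \textbf{Proof of \eqref{pa} and \eqref{pb}.} Write $D_\eps(t):=D_\eps(c_\eps(t))$. By Fatou's lemma, $\liminf D_\eps(t)<\infty$ for a.e.~$t$. For such $t$, Theorem \ref{static} gives $\mu_t=\sigma\|V_t\|$ and $|\nabla c(t)|\le2\|V_t\|$. Being rectifiable, the unoriented varifold $V_t$ is determined by $\mu_t$.

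Let $Q_\eps(t)$ and $Q(t)$ be the time integrands on the two sides of \eqref{pa} or \eqref{pb}. By \eqref{firstvar}, Lemma \ref{young} and Theorem \ref{planar}, $Q_\eps(t)\to Q(t)$ along every subsequence on which $D_\eps(t)$ is bounded. Hence $Q$ is measurable, and $(Q_\eps-Q)1_{\{D_\eps\le L\}}\to0$ a.e.~for every $L$. Since $|\{D_\eps>L\}|\le C/L$, we have $Q_\eps\to Q$ in measure. The $Q_\eps$ are equi-integrable because $\av m\le C+\eps^2D_\eps$. This proves \eqref{pa} and \eqref{pb}. By duality $H\in L^2(d\|V_t\|dt)$, so assertion 2 holds.

3. \textbf{Proof of \eqref{pc}.} By \eqref{paths} and \eqref{pb}, the left-hand side of \eqref{pc} is asymptotically bounded by $C\|\chi\|_{L^2}(\iint(X\cdot\nu)^2)^{1/2}$. Along a subsequence we can therefore define a normal field $v\in L^2$ by \eqref{pc} with $\Xi=F$. The same bound, applied to differences, shows that it suffices to verify \eqref{pc} for one field for each $\chi$ in a set with dense span. If $\lambda=0$, we apply it to $\Xi-F$ and are done.

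Let $\lambda>0$. The operator $\mathsf A\chi:=g'(\theta)\chi-j*\chi$ is bounded and self-adjoint on $L^2(\R)$, and $\mathsf A\theta'=0$. The identity
\[
(\mathsf A\chi,\chi)_{L^2}=\frac12\int\!\!\int j(\rho-s)\,\theta'(\rho)\theta'(s)\Big(\frac\chi{\theta'}(\rho)-\frac\chi{\theta'}(s)\Big)^2d\rho\,ds
\]
shows that its kernel is $\R\theta'$. Hence the functions $\mathsf A(\zeta(\theta)\theta')$ with $\zeta\in C_c^\infty(-1,1)$ are dense in $\{\theta'\}^\perp$. Such a function is the profile of $\Xi:=\Lc Y+f''(u)Y$, where $Y:=\zeta(\tilde u)F$. Since $\dot w=\Lc\dot u+f''(u)\dot u$,
\[
\int_{t_1}^{t_2}\eps\av{\dot u\,X\cdot\Xi}\,dt=\eps\av{w\,X\cdot Y}\Big|_{t_1}^{t_2}-\int_{t_1}^{t_2}\eps\av{w\,\partial_t(X\cdot Y)}\,dt+O(\eps).
\]
The error comes from commuting $X$ with $\Lc$. As $\lambda>0$, we have $\av m\le C\av{e(u)}\le C$ at all times, and \eqref{reg} gives $|\dot Y|\le C(k+|\nabla k|)*|\dot u|$. By \eqref{paths}, the right-hand side is $O(\eps)$, as required.

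4. \textbf{Proof of \eqref{pd}.} By Lemma \ref{blowup} and \eqref{close}, $\mathcal Gu$ has profile $\chi=\theta'$ if $\lambda=0$, and
\[
\chi(\rho)=\frac12\int j(s)\,s\,\big(\theta(\rho+s)-\theta(\rho)\big)\,ds
\]
if $\lambda>0$. In both cases $(\chi,\theta')_{L^2}=\sigma$. For $\lambda=0$ this is equipartition of energy. For $\lambda>0$ it is the one-dimensional form of \eqref{local}, with $\eps=1$, $u=\theta(\rho+t)$ and $\phi=\rho$. Now \eqref{pd} follows from \eqref{local} and \eqref{pc}.
\end{proof}

Equation \eqref{AC1} is an ordinary differential equation in $L^\infty(\T^n)$. By \ref{A2} and the comparison principle, its solution is global and takes values in $I$. In stretched variables it reads $\eps^2\dot u=-w$, so the energy identity gives \eqref{paths} for every $T_0$. Proposition \ref{pathlimit} and a diagonal argument yield assertions 1 and 2.

Comparing \eqref{pa} with \eqref{pc} for $\Xi=F$ gives $v=\kappa H$. Let $\phi\ge0$. We multiply \eqref{dual} by $\phi$, use \eqref{pa} and \eqref{pb}, and let $X\to\kappa H$. This gives
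\[
\lim_{\eps\to0}\int_{t_1}^{t_2}\av{\phi\,w\dot u}\,dt=-\lim_{\eps\to0}\int_{t_1}^{t_2}\eps^{-2}\av{\phi\,w^2}\,dt\le-\sigma\kappa\iint\phi|H|^2 .
\]
Together with \eqref{pd}, this is assertion 3.\hfill$\square$

\section{The Action Functional of the Ising-Kac Model}\label{secKac}
We recall the setting of \cite[Section 2]{BBP} in stretched variables; the side length of the torus plays no role. Let $\beta>1$. Let $k$ and $k_1$ be smooth, radial and compactly supported, where $k$ is a probability density. If $n=2$, we assume that $k$ satisfies \eqref{mono}. Let $\mathsf a>0$ be a Lipschitz function. The free energy density of a magnetization $\varphi$ with values in $[-1,1]$ is
\[
e_\beta(\varphi):=\frac14\int k(z)|\varphi(\cdot+z)-\varphi|^2dz+f_\beta(\varphi),\qquad f_\beta'(s)=\beta^{-1}\artanh s-s,
\]
where $f_\beta$ has minimum $0$, attained at $\pm\varphi_\beta$. The spin flip rates are $r_\pm:=\mathsf a(k_1*\varphi)(1\mp\varphi)e^{\pm\beta k*\varphi}$. For paths with $\dot\varphi\in L^1$, the rescaled large deviation functional of the Glauber dynamics is
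\begin{gather*}
\mathcal I_\eps(\varphi):=\eps^{-2}\int_0^{T_0}\av{\mathsf L(\varphi,\eps^2\dot\varphi)}\,dt,\\
\mathsf L(\varphi,\psi):=\frac1{2\beta}\sup_{p\in\R}\big\{p\psi-r_+(e^p-1)-r_-(e^{-p}-1)\big\}.
\end{gather*}

Restrict $e_\beta$ to functions with $|u|\le\tanh\beta$, divide $u$ by $\varphi_\beta$, and multiply the energy by a suitable constant. Then \ref{A1}-\ref{A3} hold with $\eta=\eps$, because $1+f_\beta''>0$. Formulas \eqref{pa}-\eqref{pd} are invariant under this change of units. We may therefore use them in the original units, where $g=\beta^{-1}\artanh$, $\tilde u=\tanh(\beta k*u)$, the profile $\theta$ connects $\pm\varphi_\beta$, and $\sigma$ is the surface tension. The mobility of \cite{BBP} is
\[
\mathsf m:=\beta\Big(\int_\R\frac{\theta'(\rho)^2}{M[\theta_{\nu,\rho}](0)}\,d\rho\Big)^{-1},\qquad M[u]:=\frac{2\mathsf a(k_1*u)}{\cosh(\beta k*u)} .
\]
Below, $\iint$ stands for $\int_0^{T_0}\!\int\cdot\;d\|V_t\|dt$.

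\begin{Theorem}[\textbf{Lower Bound for the Action}]\label{kac}
Let $\av{e_\beta(\varphi_\eps(0))}+\mathcal I_\eps(\varphi_\eps)\le C$. Along a subsequence, the free energy measures converge in space-time to $\sigma\|V_t\|dt$, where $V_t$ is an integral varifold for a.e.~$t$, with $H\in L^2(d\|V_t\|dt)$. There is a normal velocity $v\in L^2(d\|V_t\|dt)$ in the sense that
\begin{equation}\label{L2flow}
\Big|\iint\partial_t\phi+v\cdot\nabla\phi\Big|\le C\|\phi\|_\infty\qquad\text{for all }\phi\in C_c^2(\T^n\times(0,T_0)).
\end{equation}
Moreover, with the supremum taken over all such $\phi$ with values in $[0,1]$,
\[
\liminf_{\eps\to0}\mathcal I_\eps(\varphi_\eps)\ge\frac1{4\mathsf m}\iint|v-\mathsf m\sigma H|^2+\sigma\sup_\phi\iint\big(\phi\,v\cdot H-\partial_t\phi-v\cdot\nabla\phi\big).
\]
In particular, suppose that $\varphi_\eps(\cdot/\eps,\cdot)$ converges weakly to $\pm\varphi_\beta$ on the two sides of a smoothly evolving hypersurface $\Gamma_t$ with normal velocity $v_{\Gamma_t}$. Then
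\begin{equation}\label{smooth}
\liminf_{\eps\to0}\mathcal I_\eps(\varphi_\eps)\ge\frac1{4\mathsf m}\int_0^{T_0}\!\!\int_{\Gamma_t}|v_{\Gamma_t}-\mathsf m\sigma H_{\Gamma_t}|^2\,d\mathcal H^{n-1}dt .
\end{equation}
\end{Theorem}

\begin{Remark}\upshape
The supremum vanishes for smooth evolutions and measures the cost of nucleation. In \cite[Theorem 2.1]{BBP}, inequality \eqref{smooth} is proved for sequences of a prescribed one-dimensional form, and it is shown to be attained. We do not address the matching upper bound for non-smooth paths.
\end{Remark}

\begin{proof}[Proof of Theorem \ref{kac}]
We omit the index of $\varphi_\eps$ and set $\psi:=\eps^2\dot\varphi$. Let $(q,q')_*:=\eps^{-2}\int_0^{T_0}\av{qq'}\,dt$, with norm $\|\cdot\|_*$.

1. \textbf{A priori bounds.} Let $w_\beta:=\beta^{-1}\artanh\varphi-k*\varphi$. Shifting $p$ by $\beta w_\beta$ gives, as in \cite{BBP},
\begin{equation}\label{split}
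2\beta\mathsf L(\varphi,\psi)=\beta w_\beta\psi+(\sqrt{r_+}-\sqrt{r_-})^2+\sup_p\big\{p\psi-2\sqrt{r_+r_-}(\cosh p-1)\big\}.
\end{equation}
On $\{|\varphi|=1\}$ we have $\psi=0$ a.e., and $w_\beta\psi$ is read as $0$. By \eqref{split}, the positive part of $w_\beta\psi$ is integrable. Truncating $\artanh$ then shows that $w_\beta\psi$ is integrable and that \eqref{local} holds for $\varphi$. Since
\begin{equation}\label{drift}
r_--r_+=2\mathsf a(k_1*\varphi)\cosh(\beta k*\varphi)\big(\varphi-\tanh(\beta k*\varphi)\big),
\end{equation}
integration of \eqref{split} yields
\begin{equation}\label{apriori}
\sup_t\av{e_\beta(\varphi)}+\|\varphi-\tanh(\beta k*\varphi)\|_*^2+(\min\{\psi^2,|\psi|\},1)_*\le C .
\end{equation}

2. \textbf{A regular path.} Extend $\varphi$ by reflection at $T_0$, and let $q^\circ(t)$ denote the mean of $q$ over $[t,t+\eps^2]$. We have $|\varphi^\circ-\varphi|+\eps^2|\partial_t\varphi^\circ|\le C\min\{1,|\psi|^\circ\}$. The square of the right-hand side is at most $C(\min\{\psi^2,|\psi|\})^\circ$. Set $u:=\tanh(\beta k*\varphi^\circ)$ and $d:=\varphi-u$. The quantity $w$ associated with $u$ is $k*(\varphi^\circ-u)$. Hence \eqref{apriori} gives
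\[
\|d\|_*+\|w\|_*+\|\eps^2\dot u\|_*\le C .
\]
On $[-1,1]$, $f_\beta(s)$ is comparable to $(s^2-\varphi_\beta^2)^2$, so $\av{e_\beta(u)}\le C\av{e_\beta(\varphi)+d^2}$. The energy of $u$ is thus bounded at some time, and by \eqref{local} at all times. So $u$ satisfies \eqref{paths}, and Proposition \ref{pathlimit} provides $V_t$ and $v$. Estimate \eqref{L2flow} follows from \eqref{pd}. From $|f_\beta(\varphi)-f_\beta(u)|\le C\sqrt{f_\beta(u)}|d|+Cd^2$ and the analogous bound for the quadratic part we get
\begin{equation}\label{sameenergy}
\int_0^{T_0}\av{|e_\beta(\varphi)-e_\beta(u)|}\,dt\le C\eps .
\end{equation}
Hence the energy measures of $\varphi$ and $u$ have the same limit.

3. \textbf{Duality.} We claim that for every non-negative $\zeta\in C^2(\T^n\times[0,T_0])$ and both signs
\begin{equation}\label{claim}
\liminf_{\eps\to0}\big(\zeta,\mathsf L(\varphi,\pm\psi)\big)_*\ge\frac1{4\mathsf m}\iint\zeta\,|\pm v-\mathsf m\sigma H|^2 .
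\end{equation}
Let $X\in C_c^\infty(\T^n\times(0,T_0);\R^n)$, $M:=M[u]$ and $p:=\eps X\cdot F/M$. Then $|p|\le C\eps$, $\|p\|_*\le C$ and $\|\eps^2\dot p\|_*\le C\eps$. The definition of $\mathsf L$ gives
\[
2\beta\big(\zeta,\mathsf L(\varphi,\pm\psi)\big)_*\ge\pm(\zeta p,\psi)_*+(\zeta p,r_--r_+)_*-\tfrac12(\zeta p^2,r_++r_-)_*-C\eps .
\]
Integration by parts in time shows $(\zeta p,\eps^2\dot d)_*=O(\eps)$. By \eqref{pc} with $\Xi=F/M$ we obtain
\[
(\zeta p,\psi)_*\to-\frac\beta{\mathsf m}\iint\zeta\,v\cdot X .
\]
Let $\mathsf r:=|w|+|d|+(k+|k_1|)*|d|$, so that $\|\mathsf r\|_*\le C$. Taylor expansion, using \eqref{drift}, gives
\[
r_--r_+=\beta M\big(w+g'(\tilde u)d-k*d\big)+O(\mathsf r^2),\qquad r_++r_-=M+O(\mathsf r).
\]
Both remainders contribute $O(\eps)$, since $|p|\le C\eps$. The terms containing $d$ contribute
\[
\beta\eps\big(g'(\tilde u)\zeta X\cdot F-k*(\zeta X\cdot F),\,d\big)_*=O(\eps),
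\]
because $g'(\tilde u)F-k*F=\nabla k*(u-\tilde u)$ and $\|u-\tilde u\|_*+\|\eps F\|_*\le C$. By \eqref{pa}, and by \eqref{pb} with $\Xi=F/\sqrt M$, we conclude that
\[
2\beta\liminf_{\eps\to0}\big(\zeta,\mathsf L(\varphi,\pm\psi)\big)_*\ge\frac\beta{\mathsf m}\iint\zeta\Big((\mathsf m\sigma H\mp v)\cdot X-\frac12|X|^2\Big).
\]
Taking the supremum over $X$ proves \eqref{claim}.

4. \textbf{Nucleation.} Let $\phi\in C_c^2(\T^n\times(0,T_0);[0,1])$. By \eqref{split},
\[
\mathcal I_\eps(\varphi)=\big(1-\phi,\mathsf L(\varphi,\psi)\big)_*+\big(\phi,\mathsf L(\varphi,-\psi)\big)_*+\int_0^{T_0}\av{\phi\,w_\beta\dot\varphi}\,dt .
\]
To find the limit of the last term we compare \eqref{local} for $\varphi$ and for $u$. We have
\[
(\psi,\mathcal B_\phi\varphi)_*-(\eps^2\dot u,\mathcal B_\phi u)_*=(\psi,\mathcal B_\phi d)_*-\big(d,\eps^2\partial_t(\mathcal B_\phi u)\big)_*=O(\eps).
\]
Here we used that $\mathcal B_\phi$ has norm $O(\eps)$ on $L^2$ and on $L^\infty$, and we split $\psi$ at $|\psi|=1$ according to \eqref{apriori}. By \eqref{sameenergy} and \eqref{pd}, the last term tends to $-\sigma\iint(\partial_t\phi+v\cdot\nabla\phi)$. Applying \eqref{claim} to the other two terms gives the lower bound.

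5. \textbf{Smooth limits.} We start from a subsequence that realizes the lower limit in \eqref{smooth}. By assertion 2 in Proposition \ref{pathlimit}, $\|V_t\|\ge\mathcal H^{n-1}\llcorner\Gamma_t$ for a.e.~$t$. Let $d_\Gamma$ be the signed distance to $\Gamma_t$. In \eqref{L2flow} take $\phi=r\zeta\,\vartheta(d_\Gamma/r)$, where $\zeta$ is a test function and $\vartheta\in C_c^\infty(\R)$ has $\vartheta'(0)=1$. Letting $r\to0$ gives $\partial_td_\Gamma+v\cdot\nabla d_\Gamma=0$, that is, $v=v_{\Gamma_t}$ a.e.~on $\Gamma_t$. By Menne's theorem \cite{Menne}, the mean curvature of an integral varifold with bounded first variation agrees, $\|V\|$-a.e.~on any $C^2$-hypersurface, with the mean curvature of that hypersurface. Hence $H=H_{\Gamma_t}$ a.e.~on $\Gamma_t$, and \eqref{smooth} follows.
\end{proof}

\end{document}
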